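# Semi-orthogonal decompositions without maximal refinements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an admissible subcategory of the derived category of a smooth projective complex variety that has no semi-orthogonal decomposition into indecomposable categories. Thus the existence half of the Jordan–Hölder property fails, and so do both chain conditions for admissible subcategories. The category consists of modules over a sheaf of dg algebras on an elliptic curve. It contains phantoms supported at infinitely many points of the curve, whereas in each of its decompositions all components but one have finite support.

*2020 Mathematics Subject Classification:* 14F08, 18G80, 16E45.

*Key words:* semi-orthogonal decomposition, admissible subcategory, phantom, Noetherian conjecture.

## 1. Introduction

For a projective scheme $X$ over $\mathbb C$, and much more generally, Bondarko [Bon] constructed an order-reversing bijection between the semi-orthogonal decompositions of $\operatorname{Perf}(X)$ and those of $D^b(X)=D^b(\operatorname{coh}X)$. We study the basic finiteness question about these ordered sets: can every decomposition be refined until its components are indecomposable? The answer turns out to be negative, already for smooth $X$.

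We work over $k=\mathbb C$. All subcategories are strictly full and triangulated.

**Definition 1.1.** Let $\mathcal T$ be a triangulated category.

1. A *(semi-orthogonal) decomposition* of $\mathcal T$ is a finite sequence of subcategories $(\mathcal T_1,\dots,\mathcal T_r)$ that generate $\mathcal T$ and satisfy $\operatorname{Hom}(\mathcal T_i,\mathcal T_j)=0$ for $i<j$. For $r=2$ we write $(\mathcal L,\mathcal R)$.
2. A subcategory is *admissible* if its embedding has both adjoints. Two subcategories are *orthogonal* if all morphisms between them, in both directions, vanish.
3. A non-zero category is *indecomposable* if it has no decomposition with two non-zero components. A decomposition is *maximal* if all its components are indecomposable.

**Theorem 1.2.** *There exist a smooth projective rational variety $X$, an admissible subcategory $\mathcal C\subset D^b(X)$, and an infinite sequence of non-zero pairwise orthogonal admissible subcategories $\mathcal P_n\subset\mathcal C$ with the following properties.*

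1. *In every decomposition of $\mathcal C$, one component contains all but finitely many $\mathcal P_n$.*
2. *Consequently, $\mathcal C$ has no maximal decomposition, and the decomposition $(\mathcal C,\mathcal C^\perp)$ of $D^b(X)$ has no maximal refinement.*
3. *Admissible subcategories of $D^b(X)$ satisfy neither the ascending nor the descending chain condition.*

**Remark 1.3.**

1. The components of a maximal decomposition are known not to be unique [BGS], [Ku2]. Theorem 1.2(2) says that such a decomposition need not exist, even for a smooth and proper category of geometric origin.
2. Kuznetsov [Ku1, §9] deduced the chain conditions from his non-vanishing conjecture for Hochschild homology. After the discovery of phantoms they remained as the *Noetherian conjecture*; see [Pi1, §2]. Part 3 disproves it. Part 2 says considerably more: an infinite chain shows that some process of refinement does not stop, whereas for $\mathcal C$ no such process stops.
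3. Each $\mathcal P_n$ is equivalent to Krah's phantom $\mathcal P$ [Kra]. Ma, Xiong and Yang [MXY] found infinitely many inequivalent phantoms on one surface, but that statement does not give an infinite semi-orthogonal family.
4. We do not prove that $D^b(X)$ itself has no maximal decomposition. Whether a smooth projective variety with this property exists is left open.

The category $\mathcal C$ comes from a *cellular algebra* on an elliptic curve (Definition 2.2.1). This is a path algebra whose arrows are bimodules supported on an infinitesimal neighbourhood of the diagonal. Theorem 3.2.1 says that, after a modification at finitely many points, all components but one of any decomposition have finite support. The other ingredient is the following statement.

**Theorem 1.4.** *Every smooth connected curve has a dense open subset $U$ carrying a directed cellular algebra $T$ with the following property. For infinitely many $p\in U$, the category $D^b(T)$ has a subcategory equivalent to $\mathcal P$ and supported at $p$.*

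In §2 we state the results that we quote and introduce cellular algebras. In §3 we study their decompositions and deduce Theorem 1.2 from Theorem 1.4, which is proved in §4. In §5 we give two corollaries and discuss the origins of the arguments.

## 2. Preliminaries

In §2.1 we collect known facts. In §2.2 we define cellular algebras and embed their derived categories into those of varieties.

### 2.1. Notation and known results

Modules are right dg modules, paths are composed from left to right, and $\otimes$ means $\otimes_k$. We put $\operatorname{Hom}^*(x,y)=\bigoplus_i\operatorname{Hom}(x,y[i])$, and call a category *Ext-finite* if these spaces are finite-dimensional.

We write $\operatorname{Loc}(\mathcal Z)$ for the localizing subcategory generated by $\mathcal Z$. A subcategory is *dense* if every object is a summand of one of its objects. For a dg algebra $A$ we identify bimodules with modules over $A^e=A\otimes A^{op}$, and we put $x^\vee=\operatorname{RHom}_A(x,A)$.

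**Theorem 2.1.1.**

1. *[Nee] Let $\mathcal Z$ be a thick subcategory of compact objects of a compactly generated category $\mathcal T$. Every morphism from a compact object to an object of $\operatorname{Loc}(\mathcal Z)$ factors through an object of $\mathcal Z$. The functor $\mathcal T^c/\mathcal Z\to(\mathcal T/\operatorname{Loc}\mathcal Z)^c$ is fully faithful with dense image.*
2. *[Tho, Theorem 2.1] A dense subcategory of an essentially small category $\mathcal T$ contains every object whose class in $K_0(\mathcal T)$ is zero.*
3. *[Or1, Theorem 4.15] Suppose that an Ext-finite pretriangulated dg category has a decomposition whose components are derived categories of smooth projective varieties. Then it embeds admissibly into $D^b(X)$ for a smooth projective $X$.*
4. *[BK], [BvdB], [Or1] A left or right admissible subcategory of such a $D^b(X)$ has a classical generator with smooth and proper dg endomorphism algebra. It is admissible in every Ext-finite category that contains it.*
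5. *[Kra] The derived category of the blow-up of $\mathbb P^2$ at ten general points has an admissible subcategory $\mathcal P\ne0$ with $K_0(\mathcal P)=0$.*
6. *[Lau], [Rot] Let $B$ be an elliptic curve, $\mathscr D$ its sheaf of differential operators, and $B^\natural$ the connected algebraic group of line bundles with connection on $B$. The bounded derived category of coherent right $\mathscr D$-modules is equivalent to $D^b(B^\natural)$. Up to shift, the derived fibre at $L$ of the image of $\mathcal H$ is $R\Gamma(B,\mathcal H\otimes^L_{\mathscr D}L)$.*

We also use two elementary facts.

**Lemma 2.1.2.**

1. *Let $\mathcal L,\mathcal R$ be thick subcategories of an idempotent complete $\mathcal T$. If $\operatorname{Hom}(\mathcal L,\mathcal R)=0$ and they generate $\mathcal T$ as a thick subcategory, then $(\mathcal L,\mathcal R)$ is a decomposition.*
2. *An open submonoid $O$ of a connected algebraic group is the whole group.*

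*Proof.* 1. The objects $x$ that fit into a triangle $l\to x\to r$ with $l\in\mathcal L$ and $r\in\mathcal R$ form a triangulated subcategory. The triangle is functorial, so an idempotent of $x$ splits it. Hence this subcategory is thick.

2. For every $g$, the non-empty open sets $O$ and $gO^{-1}$ meet. ∎

### 2.2. Cellular algebras

Let $Y$ be a smooth connected curve or $\operatorname{Spec}k$.

**Definition 2.2.1.**

1. A *differential bimodule* is a coherent sheaf on $Y\times Y$ that is set-theoretically supported on the diagonal and is locally free over each factor. We regard it as a sheaf of $\mathcal O_Y$-bimodules on $Y$.
2. Let $S=\mathcal O_Y^m$, with idempotents $e_1,\dots,e_m$. Let $V=V_1\oplus\dots\oplus V_s$, where each $V_a$ is an $S$-bimodule that is differential and lies in a single degree. A *cellular algebra* is the tensor algebra $T=T_S(V)$ with a differential such that $dS=0$ and $dV_a\subset T_S(V_1\oplus\dots\oplus V_{a-1})$.
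3. We call $T$ *directed* if $e_iVe_j=0$ for $i\ge j$, and *augmented* if $d$ preserves the ideal $J=V\otimes_ST$. We call it *proper* if its total cohomology is a coherent right $\mathcal O_Y$-module. Directed algebras are augmented and proper.
4. A *triangular algebra* is a sheaf of dg algebras $A$ with a complete set of orthogonal idempotents $f_1,\dots,f_r$ such that $f_iAf_i=\mathcal O_Y$, $f_iAf_j=0$ for $i>j$, and each $f_iAf_j$ is a bounded complex of differential bimodules.

For an algebra $T$ of either kind, $D(T)$ is the derived category of $T$-modules with quasi-coherent cohomology. Its subcategory $\operatorname{Perf}(T)$ of compact objects is generated by the modules $\mathcal E\otimes_ST$, where $\mathcal E$ is a vector bundle placed at a vertex. We write $D^b(T)$ for the modules with coherent total cohomology. The *support* of an object is the support of its cohomology, and that of a subcategory is the union of the supports of its objects. For affine $Y$ we identify $T$ with its algebra of global sections.

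A cellular algebra has the standard resolution
$$0\to T\otimes_SV\otimes_ST\to T\otimes_ST\to T\to0.\tag{2.1}$$
Its left term has a finite filtration with quotients $T\otimes_SV_a\otimes_ST$. Hence $D^b(T)\subset\operatorname{Perf}(T)$, with equality if $T$ is proper. For triangular algebras, equality follows from the finiteness of the reduced bar resolution.

For $Y=\operatorname{Spec}k$, let $\underline{\dim}\,x=(\chi(xe_i))_i$ be the *dimension vector* of $x\in D^b(T)$, and put $v=(\chi(e_iVe_j))_{i,j}$. Then (2.1) gives
$$\chi(x,y)=\underline{\dim}\,x\cdot(1-v)\cdot(\underline{\dim}\,y)^{\mathsf t}.\tag{2.2}$$

We call a homomorphism $A\to A'$ a *finite localization* if there is a set $\mathcal N$ of perfect $A$-modules, killed by $-\otimes^L_AA'$, such that the cone of $x\to x\otimes_A^LA'$ lies in $\operatorname{Loc}(\mathcal N)$ for all $x$. It suffices to check this on generators $x$.

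If $x$ is restricted from $A'$, this cone is also right orthogonal to $\mathcal N$, and so it vanishes. Thus restriction is fully faithful, and $D(A')=D(A)/\operatorname{Loc}(\mathcal N)$. For dg algebras, a tensor product of finite localizations is a finite localization, as one sees by changing one factor at a time.

**Proposition 2.2.2.** *Let $T$ be a cellular algebra.*

1. *There is a triangular algebra $A$ with a finite localization $A\to\operatorname{Mat}_{\ell+1}(T)$ whose opposite is also a finite localization. If $\mathcal O_Y$ is central in $T$, it is central in $A$.*
2. *If $Y$ is projective and $T$ is proper, then $D^b(T)$ embeds admissibly into the derived category of a smooth projective rational variety.*

*Proof.* 1. Give the $V_a$ positive integer lengths $w_a$, and let $T_{\le j}$ be spanned by the tensors of total length at most $j$. Choosing the lengths successively, we arrange that $dV_a\subset T_{\le w_a-1}$. Put $\ell=\max w_a$ and $A=(T_{\le j-i})_{0\le i,j\le\ell}$.

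For each integer $i\le\ell$, the row $Q_i=(T_{\le j-i})_{0\le j\le\ell}$ is an $S$–$A$-bimodule. For $i\ge0$ it is the $i$-th row of $A$. Put $\bar Q_i=Q_i/Q_{i+1}$, and let $\mathcal N$ consist of the modules $\mathcal E\otimes_S\bar Q_i$ with $0\le i<\ell$. They are perfect. They are killed by induction, since each of $Q_0,\dots,Q_\ell$ induces the row $Q=(T,\dots,T)=\bigcup_iQ_i$.

The associated graded algebra of $T$ is $T_S(V)$ with zero differential. Separating the first letter of a tensor, we obtain
$$\bar Q_i\cong\bigoplus_aV_a\otimes_S\bar Q_{i+w_a}\qquad(i<0).$$
By descending induction, all $\mathcal E\otimes_S\bar Q_i$ lie in $\operatorname{Loc}(\mathcal N)$. Hence so do the modules $\mathcal E\otimes_S(Q/Q_i)$, as required. The construction is left-right symmetric, which gives the claim about opposites.

2. The category $\operatorname{Perf}(A)$ is Ext-finite and has a decomposition into copies of $D^b(Y)$. Restriction embeds $D^b(T)$ into $D^b(A)=\operatorname{Perf}(A)$, and induction is left adjoint to this embedding. By Theorem 2.1.1(3,4), $D^b(T)$ is admissible in some $D^b(X')$. Finally, embed $X'$ into a large projective space, blow it up, and apply the blow-up formula. ∎

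## 3. Main results

Fix an elliptic curve $B$ with generic point $\eta$. In §3.1 we restrict decompositions to fibres and study two special kinds of fibres. In §3.2 we attach one fibre of each kind to a given algebra. In §3.3 we prove Theorem 1.2.

### 3.1. Decompositions of fibres

Let $T$ be a cellular algebra on $B$, and let $t$ be a local parameter at $p\in B$. We say that $T$ *has a fibre at $p$* if
$$tV_p=V_pt\quad\text{and}\quad ta-at\in t^2V_p\ \text{ for all }a\in V_p .$$
The same conditions then hold for $T_p$. The *fibre* $F=T_p/tT_p$ is a cellular algebra over $k$, with generators $V_p/tV_p$.

For $x\in D^b(T)$ put $\bar x=x_p\otimes^L_{T_p}F$. Its underlying complex is $x_p\otimes^L_{\mathcal O_p}k$. Hence $\underline{\dim}\,\bar x$ is the *rank vector* of $x$, that is, the vector of generic Euler characteristics of the $xe_i$. In particular, it does not depend on $p$.

**Proposition 3.1.1.** *Let $T$ be a proper cellular algebra on $B$, and let $(\mathcal L,\mathcal R)$ be a decomposition of $D^b(T)$.*

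1. *For $x\in\mathcal L$ and $y\in\mathcal R$, the complex of sheaves $R\mathcal Hom_T(x,y)$ is acyclic.*
2. *If $T$ has a fibre $F$ at $p$, then the thick subcategories $\mathcal L_p,\mathcal R_p$ generated by the images of $\mathcal L,\mathcal R$ form a decomposition of $D^b(F)$.*

*Proof.* 1. The two pull-backs of a left $\mathscr D$-module $N$ to an infinitesimal neighbourhood of the diagonal are canonically identified. This gives isomorphisms $N\otimes_{\mathcal O}V'\cong V'\otimes_{\mathcal O}N$ for differential bimodules $V'$. They are natural in both arguments and compatible with tensor products. Thus $y\otimes_{\mathcal O}N$ is a $T$-module, functorially in $N$.

In particular,
$$\mathcal H(x,y)=R\mathcal Hom_T(x,y\otimes_{\mathcal O}\mathscr D)$$
is a complex of right $\mathscr D$-modules. It has bounded coherent cohomology, and
$$\mathcal H(x,y)\otimes^L_{\mathscr D}L\cong R\mathcal Hom_T(x,y\otimes_{\mathcal O}L)\qquad(L\in B^\natural).$$
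Indeed, both assertions are clear for $x=\mathcal E\otimes_ST$, and so they hold for every perfect $x$.

Take classical generators $x_0$ of $\mathcal L$ and $y_0$ of $\mathcal R$. By Theorem 2.1.1(6), the set of $L\in B^\natural$ with $\operatorname{Hom}^*(x_0,y_0\otimes_{\mathcal O} L)=0$ is open. This set is the submonoid $\{L:\mathcal R\otimes_{\mathcal O} L\subset\mathcal R\}$, so it is all of $B^\natural$.

Therefore, for all $x\in\mathcal L$ and $y\in\mathcal R$, every fibre of the transform of $\mathcal H(x,y)$ vanishes. Hence $\mathcal H(x,y)=0$. It remains to take $L=\mathcal O$.

2. Let $x\in\mathcal L$ and $y\in\mathcal R$. Since $x$ is perfect, $R\mathcal Hom_T(x,-)$ commutes with taking stalks. We have $T_\eta=T_p[t^{-1}]$, so part 1 at $p$ and at $\eta$ gives
$$\operatorname{RHom}_{T_p}\big(x_p,\ y_p\otimes^L_{T_p}(T_\eta/T_p)\big)=0.\tag{3.1}$$

Filter the bimodule $T_\eta/T_p$ by the order of the pole. Conjugation by $t$ is the identity modulo $t$, so all successive quotients are isomorphic to the bimodule $F$. Since $x_p$ is compact, the complex (3.1) has an exhaustive increasing filtration whose quotients all equal $H=\operatorname{RHom}_F(\bar x,\bar y)$.

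The complex $H$ is bounded. If it were non-zero, the lowest cohomology of the first filtration step would inject into the cohomology of (3.1). Hence $H=0$, and Lemma 2.1.2(1) applies. ∎

We call a subcategory of $D^b(F)$ *invisible* if all its objects have zero dimension vector.

**Lemma 3.1.2.** *Let $F$ be a directed cellular algebra over $k$ with zero differential. Then every invisible component of a decomposition of $D^b(F)$ is zero.*

*Proof.* The algebra $F$ is a finite-dimensional graded path algebra, so it is hereditary. Thus every dg module is isomorphic in $D(F)$ to its cohomology. For graded modules $M,M'$ there is an exact sequence
$$0\to\operatorname{Ext}^1_F(M,M')[-1]\to\operatorname{Hom}^*(M,M')\to\operatorname{Hom}_F(M,M')\to0,$$
whose outer terms include all internal degrees.

Let $\mathcal A\ne0$ be a component. It is admissible by Theorem 2.1.1(3,4). Let $F\to M$ be the universal morphism to an object of $\mathcal A$; then $M\neq0$. The isomorphism $\operatorname{Hom}^*(M,M)\to\operatorname{Hom}^*(F,M)$ factors through $\operatorname{Hom}_F(M,M)$. Hence $\operatorname{Ext}_F^1(M,M)=0$.

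Let $M'$ be an indecomposable graded summand of $M$. It stays indecomposable when the grading is forgotten [GG]. An indecomposable module without self-extensions over a hereditary algebra has only scalar endomorphisms [HR, §4]. Thus $\chi(M',M')=1$, and $\underline{\dim}\,M'\ne0$ by (2.2). ∎

Put $\zeta=e^{\pi i/3}$. For $8\mid m$, let $\mathsf D_m^+$ be the even unimodular positive definite lattice generated by the root lattice $\mathsf D_m$ and $(\frac12,\dots,\frac12)$.

**Lemma 3.1.3.** *Let $F=T_S(V)$ be a proper augmented cellular algebra over $k$ with $m$ vertices, where $8\mid m$. Suppose that $V$ has an additional $\mathbb Z$-grading by "weights" that is preserved by $d$. Put $v(q)=\sum_wq^w\big(\chi(e_iV^{(w)}e_j)\big)_{i,j}$, where $V^{(w)}$ is the part of weight $w$.*

*Assume that $\det(1-v(q))=1$ and that $1-v(\zeta)$ is a Gram matrix of $\mathsf D_m^+$. Then in every decomposition $(\mathcal L,\mathcal R)$ of $D^b(F)$, one component is invisible.*

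*Proof.* The weights give an action of $\mathbb G_m$ on $F$. By semicontinuity, applied to generators, the set of $\lambda\in\mathbb G_m$ with $\operatorname{Hom}^*(\mathcal L,\lambda^*\mathcal R)=0$ is open. It is a submonoid, so $\mathbb G_m$ preserves $\mathcal R$, and hence $\mathcal L$.

Consider the bounded derived category of modules with a $\mathbb Z/6$-grading by weights. For $x\in D^b(F)$, the module $\operatorname{Ind}x=\bigoplus_{\lambda^6=1}\lambda^*x$ belongs to it, and every graded module is a summand of one of this form. By Lemma 2.1.2(1), the thick subcategories generated by $\operatorname{Ind}\mathcal L$ and $\operatorname{Ind}\mathcal R$ form a decomposition. Both are stable under shifts of weights.

Their weighted dimension vectors form submodules $N_{\mathcal L},N_{\mathcal R}$ of $N=(\mathbb Z[q]/(q^6-1))^m$. Decomposing the simple modules, we see that $N=N_{\mathcal L}+N_{\mathcal R}$. The graded version of (2.2) says that the sesquilinear form
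$$\langle a,b\rangle=a(q^{-1})\,\big(1-v(q^{-1})\big)\,b(q)^{\mathsf t}$$
vanishes on $N_{\mathcal L}\times N_{\mathcal R}$.

This form is non-degenerate at each sixth root of unity. There the two submodules therefore span complementary subspaces. Hence $N=N_{\mathcal L}\oplus N_{\mathcal R}$. The spectrum of $\mathbb Z[q]/(q^6-1)$ is connected, so both summands have constant rank.

At $q=\zeta$ we obtain an orthogonal decomposition of the Hermitian lattice $\mathsf D_m^+\otimes_{\mathbb Z}\mathbb Z[\zeta]$. A non-zero vector $a+\zeta b$ of this lattice has norm
$$\tfrac12\big(|a|^2+|b|^2+|a+b|^2\big)\ge2.$$
Thus every vector of norm $2$ lies in one of the summands. The roots of $\mathsf D_m$ form an irreducible system of rank $m$, so one summand is zero.

Suppose that $N_{\mathcal L}=0$. Then the dimension vectors of objects of $\mathcal R$ fill $\mathbb Z^m$. Since the form (2.2) is non-degenerate, $\mathcal L$ is invisible. The other case is symmetric. ∎

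### 3.2. Forcing components to have finite support

**Theorem 3.2.1.** *Let $T_U$ be a directed cellular algebra with $m$ vertices, $8\mid m$, on a dense open subset $U\subset B$. Let $p',p''$ be distinct points of $B\setminus U$. Then there is a proper cellular algebra $T$ on $B$, with a quasi-isomorphism $T_U\to T|_U$, that has the following property.*

*In every decomposition $(\mathcal L,\mathcal R)$ of $D^b(T)$, one of the components is supported on a finite subset of $B\setminus\{p'\}$.*

*Proof.* **Step 1: a directed extension.** Let $t$ be a local parameter at $p\in B\setminus U$. On the generic stalk of each $V_a$, the operator $\delta(x)=xt-tx$ is nilpotent and left linear. The right action is given by Taylor's formula $xf=\sum_rf^{(r)}\delta^r(x)/r!$.

Choose a left $\mathcal O_p$-lattice in this stalk that is compatible with the idempotents and stable under the nilpotent operator $t^{-2}\delta$. It is also a right lattice. It satisfies the two conditions of §3.1, because $xt=t(1+t\cdot t^{-2}\delta)x$. Multiplying the lattices in $V_1,V_2,\dots$ successively by large powers of $t$, we arrange that $dV_p\subset tT_p$.

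Doing this for all $p\in B\setminus U$, we extend $T_U$ to a directed cellular algebra on $B$. It has fibres at $p'$ and $p''$, both with zero differential. We give all generators of the fibre at $p''$ weight zero. Then $1-v(q)$ is unitriangular.

**Step 2: an elementary modification at $p''$.** Let $T=T_S(V)$ be proper and augmented, with fibres at $p'$ and $p''$ and with weights on the latter. Fix $i\ne j$ and $w\in\mathbb Z$.

Let $K=e_iKe_j$ be the complex $\mathcal O(-p'')\to\mathcal O$ of central bimodules, in degrees $-1$ and $0$. Let $\widetilde S=\operatorname{Cone}(J\to T)$, an $S$–$T$-bimodule. Define
$$T^+=T_T\big(T\otimes_SK\otimes_S\widetilde S\big)=\bigoplus_{r\ge0}T\otimes_S(K\otimes_S\widetilde S)^{\otimes_Sr}.$$
As a graded module, $\widetilde S=(S\oplus V[1])\otimes_ST$. So $T^+$ is an augmented cellular algebra with generators
$$V^+=V\oplus K\oplus(K\otimes_SV)[1],$$
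and it has fibres at $p'$ and $p''$. It has the following further properties.

- As a complex of $S$-bimodules, $\widetilde S$ is homotopy equivalent to $S$. Also $K\otimes_SK=0$, since $i\ne j$. So $T^+$ is homotopy equivalent to $T\oplus(T\otimes_SK)$, and is proper.
- The complex $K$ is contractible away from $p''$. So $T\to T^+$ is a quasi-isomorphism there, and also on the fibres at $p'$.
- The fibre of $K$ at $p''$ has zero differential. Give its terms of degrees $0$ and $-1$ the weights $w$ and $w+1$. This defines weights on the fibre of $T^+$, and
$$1-v^+(q)=\big(1-q^w(1-q)\,\mathbf 1_{ij}\big)\big(1-v(q)\big),$$
where $\mathbf 1_{ij}$ is a matrix unit.

The numbers $\zeta^w(1-\zeta)=\zeta^{w-1}$ run through the units of the Euclidean ring $\mathbb Z[\zeta]$, and these units generate it additively. Hence every element of $SL_m(\mathbb Z[\zeta])$ is a product of the matrices $1-\zeta^w(1-\zeta)\mathbf 1_{ij}$.

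After finitely many modifications we therefore reach an algebra $T$ whose fibre at $p''$ satisfies the assumptions of Lemma 3.1.3. Its fibre at $p'$ is still quasi-isomorphic to a directed algebra with zero differential.

**Step 3: comparison of the fibres.** Let $(\mathcal L,\mathcal R)$ be a decomposition of $D^b(T)$. By Proposition 3.1.1 and Lemma 3.1.3, one of $\mathcal L_{p''},\mathcal R_{p''}$ is invisible. Suppose that it is $\mathcal L_{p''}$; the other case is symmetric.

All objects of $\mathcal L$ then have zero rank vector. Decomposing the modules $e_iS$, we see that the rank vectors of objects of $\mathcal R$ fill $\mathbb Z^m$. So do the dimension vectors of objects of $\mathcal R_{p'}$. By (2.2), $\mathcal L_{p'}$ is invisible, and by Lemma 3.1.2 it is zero.

Thus a classical generator of $\mathcal L$ has zero derived fibre at $p'$. Its support is a finite set avoiding $p'$, and this set is the support of $\mathcal L$. ∎

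### 3.3. The proof of Theorem 1.2

Apply Theorem 1.4 to $B$. Shrink $U$ so that its complement has at least two points, and add isolated vertices so that $8\mid m$. Let $T$ be the algebra given by Theorem 3.2.1, and put $\mathcal C=D^b(T)$. Proposition 2.2.2(2) provides $X$.

The subcategory of objects supported at a point of $U$ is the same for $T$ and for $T_U$. So $\mathcal C$ contains copies $\mathcal P_n$ of $\mathcal P$ supported at infinitely many distinct points $p_n$. They are admissible by Theorem 2.1.1(4). Objects with disjoint supports are orthogonal, because all stalks of their $R\mathcal Hom$ vanish.

1. Let $(\mathcal C_1,\dots,\mathcal C_r)$ be a decomposition. If two components had infinite support, cutting the sequence between them would contradict Theorem 3.2.1. So all components except one, say $\mathcal C_j$, are supported on a common finite set. If $p_n$ is outside this set, then $\mathcal P_n$ is orthogonal to all $\mathcal C_i$ with $i\ne j$. Hence $\mathcal P_n\subset\mathcal C_j$.

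2. Any such $\mathcal P_n$ is a non-zero proper admissible subcategory of $\mathcal C_j$. Thus $\mathcal C_j$ is decomposable.

3. The subcategories $\mathcal P_1\oplus\dots\oplus\mathcal P_n$ form a strictly ascending chain, and their right orthogonals form a strictly descending one. ∎

## 4. Phantoms at infinitely many points

Here we prove Theorem 1.4. Choose an affine open subset $U=\operatorname{Spec}R$ of the curve and an étale function $z:U\to\mathbb A^1$. For every sufficiently large integer $n$, choose a point $p_n$ with $z(p_n)=n$. Below, $n$ runs through these integers.

In §4.1 we construct one $R$-algebra with modules $\Sigma_n$, supported at $p_n$, each of which has a single extra self-extension. In §4.2 we find one bimodule that cancels all these extensions. In §4.3 we tensor it with a phantom and replace it by a bimodule supported on the diagonal.

### 4.1. A sequence of spherical modules

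Let $\Lambda$ be the cellular algebra over $k$ with vertices $0,1,2$ and the following generators. In degree $0$ there are arrows $b:0\to1$ and $c:1\to2$, loops $x,h$ at $1$, and a loop $\nu$ at $2$. In degree $-1$ there are three arrows, with differentials
$$bh,\qquad xh-hx-x,\qquad hc-c\nu.$$
Let $e$ be the idempotent at the vertex $2$.

Define a module $E_n$, in degree $0$, by placing $k$, $k[s]/(s^{n+1})$ and $k$ at the three vertices. The arrow $b$ sends $1$ to $1$, and $c$ takes the coefficient of $s^n$. The loops act by $x=s$, $h=s\,d/ds$ and $\nu=n$.

**Lemma 4.1.1.** $\operatorname{Hom}^*_\Lambda(E_n,E_n)=k$.

*Proof.* Put $N=n+1$. By (2.1), these groups are computed by a complex in degrees $0,1,2$, with terms of dimensions
$$N^2+2,\qquad2N^2+2N+1,\qquad N^2+2N.$$
Its Euler characteristic is $1$. Its $H^0$ is $k$, since $E_n$ is generated at the vertex $0$. It remains to show that the last differential, which is the linearization of the three relations, is surjective.

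Varying $c$ and $\nu$ gives all values of the third relation. Varying $b$ gives the values $s^i$, $i>0$, of the first. Varying $x$ by the matrix unit $s^i\mapsto s^j$ changes the second relation by $j-i-1$ times this unit. The remaining $N$ coordinates are obtained by varying $h$ by $\operatorname{diag}(\lambda_0,\dots,\lambda_n)$, which changes them by $\lambda_0,\lambda_1-\lambda_0,\dots,\lambda_n-\lambda_{n-1}$. ∎

The next observation will be used twice. It says that the left and the right action of $\nu$ agree modulo an object that exceptional modules do not see.

**Lemma 4.1.2.** *Let $\Lambda'$ be a smooth dg algebra, $\varepsilon$ a closed idempotent, and $\nu\in\varepsilon\Lambda'\varepsilon$ a cycle of degree $0$. Let $Z$ be the cone of the multiplication $\Lambda'\varepsilon\otimes\varepsilon\Lambda'\to\Lambda'$, a perfect bimodule.*

*Then the endomorphism $\nu\otimes\varepsilon-\varepsilon\otimes\nu$ of $\Lambda'\varepsilon\otimes\varepsilon\Lambda'$ factors through $Z[-1]$. Moreover, $\operatorname{Hom}^*(Z,\operatorname{End}_kE)=0$ for every finite-dimensional module $E$ with $\operatorname{Hom}^*(E,E)=k$ and $\dim E\varepsilon=1$.*

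*Proof.* The composition of this endomorphism with the multiplication is zero. The functor $\operatorname{Hom}^*(-,\operatorname{End}_kE)$ takes the multiplication to the isomorphism $\operatorname{Hom}^*(E,E)\to\operatorname{End}_k(E\varepsilon)$. ∎

Let $W_1$ be the $R$-algebra obtained from $R\otimes\Lambda$ by freely adjoining a loop $y=eye$ of degree $-1$ with $dy=ze-\nu$. Put
$$W=W_1\otimes\Lambda^{op}\otimes\Lambda^{op},\qquad\Sigma_n=k(p_n)\otimes E_n\otimes E_n^*\otimes E_n^*,$$
where $y$ acts by zero. Put $\varepsilon=e\otimes e\otimes e$ and $G=\varepsilon W$. Then $\operatorname{Hom}^*(G,\Sigma_n)=k$. We write $\nu_1,\nu_2,\nu_3\in\varepsilon W\varepsilon$ for the three copies of $\nu$, and we also regard $y$ and $z$ as elements of $\varepsilon W\varepsilon$.

**Lemma 4.1.3.** $\operatorname{Hom}^*_W(\Sigma_n,\Sigma_n)=k\oplus k\theta$, *where $\theta$ has degree $3$.*

*Proof.* By the Künneth formula it suffices to treat the $W_1$-module $\Sigma=k(p_n)\otimes E_n$. Adjoining $y$ gives a triangle
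$$\operatorname{RHom}_{W_1}(\Sigma,\Sigma)\to\operatorname{RHom}_{R\otimes\Lambda}(\Sigma,\Sigma)\to\operatorname{RHom}_R(k(p_n),k(p_n))[-1].$$
The middle term has one-dimensional cohomology in degrees $0,1$, and the last term in degrees $1,2$.

The class of degree $1$ in the middle is the extension $(R/\mathfrak m_{p_n}^2)\otimes E_n$. The element $ze-\nu$ acts on it non-trivially, so it is not an $H^0(W_1)$-module. Hence the two classes of degree $1$ cancel, which gives the claim. ∎

### 4.2. Cancelling all the classes $\theta$ at once

Let $\mathcal Z_1\subset\operatorname{Perf}(W)$ consist of the objects $Z$ with $\operatorname{Hom}^*(Z,\Sigma_n)=0$ for all $n$. The two extra tensor factors of $W$ are needed for the following proposition.

**Proposition 4.2.1.** *There exist a morphism $G'\to G$ in $\operatorname{Perf}(W)$ with cone in $\mathcal Z_1$, and a triangle*
$$G'[2]\to G\to C\to G'[3],$$
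*such that $\theta$ acts non-trivially on $\operatorname{Hom}^*(C,\Sigma_n)=k\oplus k[-3]$ for every $n$.*

*Proof.* **Step 1: an extension of $W$.** Let $Z$ be the $\Lambda^e$-module of Lemma 4.1.2 for $(\Lambda,e,\nu)$, represented by a finite twisted complex of projective modules. Let $\Lambda_2=T_{\Lambda^e}(Z^\vee\otimes Z[1])$, with the evaluation $Z^\vee\otimes Z\to\Lambda^e$ added to the differential.

A $\Lambda_2$-module is a $\Lambda^e$-module $M$ together with a contraction of the complex $\operatorname{Hom}(Z,M)$. Lemma 4.1.2 now has two consequences.

- Taking $M=\Lambda_2$, we find $w\in(e\otimes e)\Lambda_2(e\otimes e)$ of degree $-1$ with $dw=\nu\otimes e-e\otimes\nu$.
- Each $E_n\otimes E_n^*$ can be made into a $\Lambda_2$-module. The element $w$ acts on it by zero, for degree reasons.

Adjoin the same generators to the $R$-algebra $W_1\otimes\Lambda^{op}$, and tensor the result with the third factor $\Lambda^{op}$. We obtain an algebra
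$$T_W(N_2),\qquad N_2=Z_2^\vee\otimes_{R\otimes\Lambda^{op}}Z_2[1].$$
Here $Z_2\in\mathcal Z_1$ is induced from $Z$ along the first two factors, and $\Lambda^{op}$ acts on it on the left through the third. Exchanging the last two factors gives $Z_3$ and $N_3$. Put $W'=T_W(N_2\oplus N_3)$, with both evaluations added to the differential. It contains two copies $w_2,w_3\in\varepsilon W'\varepsilon$ of $w$, with $dw_j=\nu_1-\nu_j$.

Filter the $W$-module $\varepsilon W'/G$ by tensor length. Its quotients are sums of modules of the form $M\otimes_{R\otimes\Lambda^{op}}Z_j$. These tensor products are derived, since $Z_j$ is homotopically flat over $R\otimes\Lambda^{op}$. Hence $\varepsilon W'/G\in\operatorname{Loc}(\mathcal Z_1)$.

**Step 2: a cycle of degree $-2$.** Put $y_j=y+w_j$, so that $dy_j=z-\nu_j$. By construction $z$ is central, $y_2$ commutes with $\nu_3$, and $y_3$ commutes with $\nu_2$. Therefore
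$$u=y_2y_3+y_3y_2$$
satisfies $du=[z-\nu_2,y_3]+[z-\nu_3,y_2]=0$.

The cycle $u$ defines a morphism $G[2]\to\varepsilon W'$. By Theorem 2.1.1(1), its composition with $\varepsilon W'\to\varepsilon W'/G$ factors through an object of $\mathcal Z_1$. So there is a morphism $G'\to G$ with cone in $\mathcal Z_1$ such that $u$ lifts to $u':G'[2]\to G$. Let $C$ be the cone of $u'$.

Suppose that $M$ is a $W'$-module with $\operatorname{Hom}_W^*(\mathcal Z_1,M)=0$. Then $\operatorname{Hom}^*_W(-,M)$ takes each of $G'$, $G$ and $\varepsilon W'$ to $H^*(M\varepsilon)$, and it takes $u'$ to multiplication by $u$. In particular, $\operatorname{Hom}^*(C,\Sigma_n)=k\oplus k[-3]$.

**Step 3: a test module.** Consider the dg algebra $Q=\mathcal O_{p_n}\langle y\rangle/(y^4)$, with $dy=z-n$. We have $d(y^2)=0$ and $d(y^3)=(z-n)y^2$, so $H^*Q=k\oplus ky^2$.

By Step 1, $\widetilde\Sigma=Q\otimes E_n\otimes E_n^*\otimes E_n^*$ is a $W'$-module. On it, $y$ acts through $Q$ and $w_2,w_3$ act by zero. So $u$ acts on $\widetilde\Sigma\varepsilon=Q$ as $2y^2$.

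Since $W$ lies in non-positive degrees, truncation gives a triangle of $W$-modules
$$\Sigma_n[2]\to\widetilde\Sigma\to\Sigma_n\to\Sigma_n[3],$$
whose last arrow is a multiple of $\theta$. Thus $\operatorname{Hom}^*(\mathcal Z_1,\widetilde\Sigma)=0$. As $u$ has rank one on $H^*Q$, Step 2 gives $\dim\operatorname{Hom}^*(C,\widetilde\Sigma)=2$. If $\theta$ acted by zero on $\operatorname{Hom}^*(C,\Sigma_n)$, the triangle would give dimension $4$. ∎

For a $W$-bimodule $M$, put $\varphi_n(M)=\operatorname{Hom}^*_W(\Sigma_n\otimes^L_WM,\Sigma_n)$. The class $\theta$ acts on this space by composition on either side. Let $\mathcal Z_2\subset\operatorname{Perf}(W^e)$ be the common kernel of the $\varphi_n$. The central element $\iota=z\otimes1-1\otimes z$ of $W^e$ acts on every bimodule.

**Corollary 4.2.2.** *There is a perfect $W$-bimodule $M_0$ with the following properties.*

1. *For every $n$, the space $\varphi_n(M_0)$ has a basis $\mu,\theta\mu,\mu\theta$, with $\mu$ of degree $0$.*
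2. *The element $\iota$ acts nilpotently on the image of $M_0$ in $\operatorname{Perf}(W^e)/\mathcal Z_2$.*

*Proof.* Using the morphisms $G\to C$ and $C[-3]\to G'$, put
$$M_0=\operatorname{Cone}\Big(G'^\vee\otimes G\longrightarrow(G'^\vee\otimes C)\oplus(C[-3]^\vee\otimes G)\Big).$$

1. For perfect modules $P,P'$ we have
$$\varphi_n(P'^\vee\otimes P)=\operatorname{Hom}^*(P',\Sigma_n)^*\otimes\operatorname{Hom}^*(P,\Sigma_n).$$
By Proposition 4.2.1, the value of $\varphi_n$ on the first summand has a basis $\alpha,\theta\alpha$, with $\alpha\theta=0$. Its value on the second has a basis $\beta,\beta\theta$, with $\theta\beta=0$. We normalize $\alpha$ and $\beta$ so that both map to $1\in\varphi_n(G'^\vee\otimes G)=k$. Then $\varphi_n(M_0)$ is the kernel of this surjection, and $\mu=\alpha-\beta$ has the required property.

2. Modulo $\mathcal Z_2$, the bimodule $M_0$ is an iterated extension of shifts of $G^\vee\otimes G=W\varepsilon\otimes\varepsilon W$. On the latter, $\iota$ is homotopic to $\nu_1\otimes\varepsilon-\varepsilon\otimes\nu_1$.

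Apply Lemma 4.1.2 to $\Lambda'=\Lambda\otimes\Lambda^{op}\otimes\Lambda^{op}$ and the modules $E_n\otimes E_n^*\otimes E_n^*$, and induce to $W^e$. It follows that this endomorphism factors through an object of $\mathcal Z_2$. Nilpotence of a central element passes to extensions. ∎

### 4.3. The proof of Theorem 1.4

Krah's surface has the full strong exceptional collection formed by $\mathcal O$, the line bundles of the ten exceptional curves, and the pull-backs of $\mathcal O(1)$ and $\mathcal O(2)$. So $\mathcal P\subset\operatorname{Perf}(\Pi)$ for a finite-dimensional triangular algebra $\Pi$.

Let $g$ be a classical generator of $\mathcal P$, and let $\Gamma$ be its dg endomorphism algebra. The bimodule $\mathcal K=g^\vee\otimes^L_\Gamma g$ is perfect over $\Pi^e$, and $g\otimes^L_\Pi\mathcal K\cong g$ as $\Gamma$–$\Pi$-bimodules.

A class in $K_0(\Pi^e)$ is determined by its dimension vector. For each vertex idempotent $f_i$, the module $f_i\mathcal K$ lies in $\mathcal P$, and so has zero dimension vector. Hence
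$$[\mathcal K]=0\quad\text{in }K_0(\Pi^e).\tag{4.1}$$
This is the only place where we use that $K_0(\mathcal P)=0$.

Put $A'=W\otimes\Pi$ and $X_n=\Sigma_n\otimes g$, a $\Gamma$–$A'$-bimodule. Apply Proposition 2.2.2(1) to the three factors of $W$, and tensor the results with $\Pi$. This gives a triangular $R$-algebra $A$ with a finite localization to a matrix algebra over $A'$. The induced homomorphism of enveloping algebras is a finite localization too. We also regard $X_n$ as a $\Gamma$–$A$-bimodule.

Call a bimodule $M$ over $A$ or $A'$ *good* if the following holds for every $n$. There is a morphism $\mu:X_n\otimes^LM\to X_n$, in the derived category of modules with a left $\Gamma$-action, such that the map
$$\operatorname{Hom}^*(X_n,X_n)^{\oplus2}\to\operatorname{Hom}^*(X_n\otimes^LM,X_n),\qquad(\phi,\psi)\mapsto\mu\circ(\phi\otimes M)-\psi\circ\mu\tag{4.2}$$
is surjective, with kernel the diagonal copy of $H^*\Gamma$. Here tensor products and $\operatorname{Hom}^*$ are taken over $A$ or $A'$, respectively.

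By Corollary 4.2.2(1) and the Künneth formula, $M_0\otimes\mathcal K$ is good. By adjunction and the full faithfulness of restriction, an $A$-bimodule is good if and only if the induced $A'$-bimodule is good.

**Proposition 4.3.1.** *There is a good perfect $A$-bimodule on which $\iota$ acts nilpotently.*

*Proof.* Let $\mathcal Z'\subset\operatorname{Perf}(A'^e)$ consist of the $M$ with $\operatorname{RHom}(X_n\otimes^LM,X_n)=0$ for all $n$. Let $\mathcal Z\subset\operatorname{Perf}(A^e)$ be its preimage, and put $\mathcal Q=\operatorname{Perf}(A'^e)/\mathcal Z'$.

A morphism $\mu$ as above is the same as a morphism $\Gamma\to\operatorname{RHom}(X_n\otimes^LM,X_n)$ in $D(\Gamma^e)$. Hence goodness depends only on the isomorphism class of a bimodule in $\mathcal Q$.

By Theorem 2.1.1(1,2), the object $Z\oplus Z[1]$ is induced from $\mathcal Z$ for every $Z\in\mathcal Z'$. Therefore $D(A^e)/\operatorname{Loc}\mathcal Z=D(A'^e)/\operatorname{Loc}\mathcal Z'$. So $\operatorname{Perf}(A^e)/\mathcal Z\to\mathcal Q$ is fully faithful with dense image.

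Call an object *torsion* if $\iota$ acts on it nilpotently. Let $\mathcal Q_0\subset\mathcal Q$ be the thick subcategory of torsion objects. Let $\mathcal S\subset\mathcal Q_0$ consist of the objects isomorphic to images of torsion objects of $\operatorname{Perf}(A^e)$.

*The class $\mathcal S$ is closed under cones.* Let $M,N\in\operatorname{Perf}(A^e)$ be torsion. A morphism between their images is given by a roof $M\leftarrow M'\to N$, where $M'$ is the fibre of a map $M\to Z$ with $Z\in\mathcal Z$. For large $r$ this map factors through the fibre $Z_r$ of $\iota^r:Z\to Z$, which is torsion and lies in $\mathcal Z$. So we may replace $M'$ by the fibre of $M\to Z_r$, which is torsion. Then the cone of $M'\to N$ is torsion.

*The subcategory $\mathcal S$ is dense in $\mathcal Q_0$.* Any $N\in\mathcal Q_0$ is a summand of the image of some $M\in\operatorname{Perf}(A^e)$. For large $r$, it is then a summand of the image of the torsion object $\operatorname{Cone}(\iota^r:M\to M)$.

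By Corollary 4.2.2(2), tensoring with $M_0$ is an exact functor $\operatorname{Perf}(\Pi^e)\to\mathcal Q_0$. So (4.1) gives $[M_0\otimes\mathcal K]=0$ in $K_0(\mathcal Q_0)$. By Theorem 2.1.1(2), the good bimodule $M_0\otimes\mathcal K$ belongs to $\mathcal S$. ∎

*End of the proof of Theorem 1.4.* Let $M$ be given by Proposition 4.3.1. It is supported on $U\times_{\mathbb A^1}U$, and the diagonal $\Delta$ is a connected component of this scheme. So $M$ splits into a summand supported on $\Delta$ and a summand supported away from it. The second summand contributes nothing to (4.2), since $X_n$ is supported at one point. We discard it.

Represent $M$ by a bounded dg bimodule whose terms are projective over $R\otimes R$. Replace it by the isomorphic object
$$R\Gamma_\Delta M=M\otimes_{R\otimes R}H^1_\Delta(R\otimes R)[-1].$$
Now $M$ is bounded and has finitely generated cohomology, and each of its elements is killed by a power of the ideal $I$ of $\Delta$. Put
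$$A^\sharp=\begin{pmatrix}A&M\\0&A\end{pmatrix}.$$

After a choice of resolutions, the triple $X_n^\sharp=(X_n,X_n,\mu)$ is a $\Gamma$–$A^\sharp$-bimodule. The complex $\operatorname{RHom}_{A^\sharp}(X_n^\sharp,X_n^\sharp)$ is the fibre of the map of complexes underlying (4.2). Since $M$ is good, the action of $\Gamma$ identifies this complex with $\Gamma$. So the thick subcategory generated by $X_n^\sharp$ is equivalent to $\operatorname{Perf}(\Gamma)=\mathcal P$. Its objects have finite-dimensional cohomology supported at $p_n$.

It remains to replace $A^\sharp$ by a directed cellular algebra. Number its vertex idempotents so that $e_iA^\sharp e_j=0$ for $i>j$; we have $e_iA^\sharp e_i=R$. Starting from $S=R^m$, we construct $T\to A^\sharp$ by induction on $j-i$.

Suppose that $T'\to A^\sharp$ has been constructed using all shorter arrows. The cone of $e_iT'e_j\to e_iA^\sharp e_j$ is a bounded complex of $I$-power torsion modules over the Noetherian ring $R\otimes R$, with finitely generated cohomology. So it contains a finitely generated quasi-isomorphic subcomplex.

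Adjoin the terms of this subcomplex as generators from $i$ to $j$. Its differential and its inclusion into the cone prescribe their differentials and their images in $A^\sharp$. The resulting map $e_iTe_j\to e_iA^\sharp e_j$ is a quasi-isomorphism.

We obtain a quasi-isomorphism $T\to A^\sharp$, where the generators of $T$ are finitely many coherent bimodules supported on $\Delta$. After removing finitely many points from $U$, they become locally free on both sides. This does not affect the modules supported at the remaining points $p_n$. ∎

## 5. Supplements and remarks

We first draw two consequences, and then discuss the relation of the proof to earlier work.

### 5.1. Two corollaries

**Corollary 5.1.1.** *There is an integer $N$ such that every projective variety $Z$ of dimension at least $N$ has a projective birational modification $Z'\to Z$ with the following property. It is an isomorphism away from one smooth point of $Z$, and both $\operatorname{Perf}(Z')$ and $D^b(Z')$ have decompositions with no maximal refinement.*

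*Proof.* Choose an embedding $X\subset\mathbb P^{N-1}$ of positive codimension. Blow up a smooth point of $Z$, and then a copy of $X$ in the exceptional divisor. The blow-up formula embeds $\mathcal C$ into $\operatorname{Perf}(Z')$, where it is admissible by Theorem 2.1.1(4). This gives the first decomposition.

A decomposition has a maximal refinement if and only if the corresponding chain of binary decompositions lies in a finite maximal chain. So the order-reversing bijection of [Bon, Theorem 3.2.7] gives the second. ∎

Hu and Schimpf [HS] showed that a variety need not have a categorical resolution that embeds into all the others. For dg algebras, a given resolution need not even contain one that is minimal under inclusion.

**Corollary 5.1.2.** *There is an object $x\in\mathcal C$ with $\operatorname{Hom}^*(x,x)=k[\xi]/(\xi^2)$, $\deg\xi=1$, such that the set of admissible subcategories of $\mathcal C$ containing $x$ has no minimal element.*

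*Proof.* Let $x$ be the module $k(p')$ placed at one vertex. Near $p'$ the algebra $T$ is quasi-isomorphic to a directed one, which gives the stated endomorphism algebra.

Let $\mathcal A$ be an admissible subcategory containing $x$. By Theorem 3.2.1, $\mathcal A^\perp$ has finite support. So $\mathcal A$ contains some $\mathcal P_n$, and $\mathcal A\cap\mathcal P_n^\perp$ is a smaller admissible subcategory containing $x$. ∎

### 5.2. On the origins of the arguments

**Remark 5.2.1.**

1. The invariance of decompositions under connected groups is due to Kawatani and Okawa [KO]. Pirozhkov [Pi2] combined it with the Fourier–Mukai transform to prove that decompositions are linear over abelian varieties. Proposition 3.1.1(1) adapts his argument to algebras in which functions are not central. Such algebras are dg versions of the D-algebras of Beilinson and Bernstein [BB].
2. Step 2 in the proof of Theorem 3.2.1 is a family version of Orlov's twisted tensor product. He used it to realize every matrix in $SL_m(\mathbb Z)$ as an Euler form [Or2]. Here the added arrows cancel away from one point, so they change the weighted Euler form of one fibre and leave the phantoms untouched.
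3. The triangular algebra in Proposition 2.2.2 is the Beilinson algebra of a Rees algebra. The algebra $\Lambda_2$ in §4.2 is a Drinfeld quotient [Dri].
4. The use of Thomason's theorem in Proposition 4.3.1 was suggested by Efimov's work [Efi], where a class in the Grothendieck group of bimodules is shown to be the only obstruction to a finite cell structure.

## References

[BB] A. Beilinson, J. Bernstein, *A proof of Jantzen conjectures*, Adv. Soviet Math. 16 (1993).

[BGS] C. Böhning, H.-C. Graf von Bothmer, P. Sosna, *On the Jordan–Hölder property for geometric derived categories*, Adv. Math. 256 (2014).

[BK] A. Bondal, M. Kapranov, *Representable functors, Serre functors, and mutations*, Math. USSR-Izv. 35 (1990).

[Bon] M. V. Bondarko, *Producing new semi-orthogonal decompositions in arithmetic geometry*, Sb. Math. 215 (2024); arXiv:2203.07315 (whose numbering we use).

[BvdB] A. Bondal, M. Van den Bergh, *Generators and representability of functors in commutative and noncommutative geometry*, Mosc. Math. J. 3 (2003).

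[Dri] V. Drinfeld, *DG quotients of DG categories*, J. Algebra 272 (2004).

[Efi] A. Efimov, *Wall finiteness obstruction for DG categories*, preprint, 2023.

[GG] R. Gordon, E. L. Green, *Graded Artin algebras*, J. Algebra 76 (1982).

[HR] D. Happel, C. M. Ringel, *Tilted algebras*, Trans. Amer. Math. Soc. 274 (1982).

[HS] X. Hu, M. Schimpf, *Minimal categorical resolutions need not exist*, arXiv:2612.34707.

[KO] K. Kawatani, S. Okawa, *Nonexistence of semiorthogonal decompositions and sections of the canonical bundle*, arXiv:1508.00682.

[Kra] J. Krah, *A phantom on a rational surface*, Invent. Math. 235 (2024).

[Ku1] A. Kuznetsov, *Hochschild homology and semiorthogonal decompositions*, arXiv:0904.4330.

[Ku2] A. Kuznetsov, *A simple counterexample to the Jordan–Hölder property for derived categories*, arXiv:1304.0903.

[Lau] G. Laumon, *Transformation de Fourier généralisée*, arXiv:alg-geom/9603004.

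[MXY] S. Ma, Y. Xiong, S. Yang, *Echoes of phantoms on rational surfaces*, arXiv:2608.11796.

[Nee] A. Neeman, *The connection between the K-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel*, Ann. Sci. École Norm. Sup. 25 (1992).

[Or1] D. Orlov, *Smooth and proper noncommutative schemes and gluing of DG categories*, Adv. Math. 302 (2016).

[Or2] D. Orlov, *Smooth DG algebras and twisted tensor product*, arXiv:2305.19799.

[Pi1] D. Pirozhkov, *Admissible subcategories of del Pezzo surfaces*, Adv. Math. 424 (2023).

[Pi2] D. Pirozhkov, *Stably semiorthogonally indecomposable varieties*, Épijournal Géom. Algébrique 7 (2023).

[Rot] M. Rothstein, *Sheaves with connection on abelian varieties*, Duke Math. J. 84 (1996); correction, ibid. 87 (1997).

[Tho] R. W. Thomason, *The classification of triangulated subcategories*, Compositio Math. 105 (1997).
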